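\documentclass{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,tikz-cd}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{remark}[equation]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\OO}{\mathcal O}
\newcommand{\Fil}{\mathrm{Fil}}
\DeclareMathOperator{\Ddim}{Ddim}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}

\title{The Cartier Map and the Diagonal Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a smooth and proper dg category in characteristic zero with nonzero Hochschild homology in degree $q\neq0$ has diagonal dimension at least $|q|+1$. The proof uses the cyclotomic structure on topological Hochschild homology. In particular, a Calabi-Yau category of dimension $n\geq1$ has diagonal dimension at least $n+1$, and we show that this bound is attained for every $n$. For a smooth projective variety we obtain more: if its diagonal dimension equals its dimension, then it is of Fano type. This confirms, in characteristic zero, the expectation of Elagin and Lunts that the two dimensions differ for most varieties. It also refutes their expectation that the diagonal dimension is upper semicontinuous in families.
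\end{abstract}

\maketitle

\section{Introduction}

The aim of this paper is to show that the diagonal of a smooth projective variety of dimension $n$ can only rarely be built from external products in $n$ steps, and to prove an analogous statement for all smooth and proper dg categories. The main statements concern derived categories in characteristic zero. The argument for dg categories, however, takes place in characteristic $p$. One of its steps resembles Rezchikov's noncommutative Cartier formula \cite{Re}, according to which the cyclotomic structure map acts like the $p$-fold cover of a circle, turning one insertion into $p$ insertions.

We first recall the problem. For an object $P$ of a triangulated category, write $\langle P\rangle_r$ for the class of direct summands of iterated extensions of $r+1$ objects, each a finite sum of shifts of $P$. The \emph{diagonal dimension} $\Ddim X$ of a smooth projective variety $X$ is the least $r$ such that
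\[ \OO_\Delta\in\langle P\boxtimes Q\rangle_r \quad\text{for some } P,Q\in\Perf(X). \]
It was introduced by Ballard and Favero \cite{BF}. Replacing $\OO_\Delta$ by the diagonal bimodule, Elagin and Lunts \cite{EL} define a Morita invariant $\Ddim A$ of a smooth and proper dg algebra $A$. It bounds the Rouquier dimension \cite{Ro} from above, and one has
\[ \dim X\leq \Ddim X\leq 2\dim X. \]
The first inequality is an equality for projective spaces, and more generally for smooth projective toric varieties \cite{FH,HHL}. Elagin and Lunts expect it to be strict for most varieties \cite[\S4]{EL}. They also expect $\Ddim$ to be upper semicontinuous in families \cite[\S1]{EL}. Olander \cite{Ol} proved their conjecture that a curve of positive genus has diagonal dimension $2$, and orbifold curves are treated in \cite{BGR}. We know of no earlier general criterion for strict inequality in higher dimensions.

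Our first theorem bounds the diagonal dimension in terms of Hochschild homology.

\begin{theorem}\label{thm:nc}
Let $A$ be a smooth and proper dg algebra over a field of characteristic zero. If $HH_q(A)\neq0$ for some $q\neq0$, then
\[ \Ddim A\geq |q|+1. \]
\end{theorem}

If $A\neq 0$ is Calabi-Yau of dimension $n$, meaning that its Serre bimodule is $A[n]$, then $HH_n(A)\cong HH^0(A)\neq0$. If $X$ has dimension $n$, then $HH_n(X)=H^0(X,\omega_X)$. We thus obtain the following.

\begin{corollary}\label{cor:cy}
Let $n\geq1$. In characteristic zero, a nonzero smooth and proper Calabi-Yau category of dimension $n$ has diagonal dimension at least $n+1$. So does a smooth projective $n$-fold carrying a nonzero regular $n$-form.
\end{corollary}

\begin{remark}
These bounds are optimal. For every $n\geq1$ there is a Calabi-Yau $n$-fold of diagonal dimension exactly $n+1$ (Proposition \ref{prop:sharp}).
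\end{remark}

A variety has a generic point, and this allows us to sharpen Corollary \ref{cor:cy}. Recall that $X$ is \emph{of Fano type} if there is an effective $\Q$-divisor $D$ such that $(X,D)$ is klt and $-(K_X+D)$ is ample.

\begin{theorem}\label{thm:fano}
Let $X$ be a smooth connected projective variety over an algebraically closed field of characteristic zero. If $\Ddim X=\dim X$, then $X$ is of Fano type.
\end{theorem}

A variety of Fano type has big anticanonical class, is rationally connected \cite{Zh}, and is a Mori dream space \cite{BCHM}. The failure of any one of these properties therefore forces $\Ddim X>\dim X$. This confirms the first expectation of Elagin and Lunts, and it shows that the second one is false.

\begin{corollary}\label{cor:family}
Over an algebraically closed field of characteristic zero, there is a smooth projective family of rational surfaces $X_\tau$ over a pointed smooth connected affine curve $(T,0)$ such that $\Ddim X_0=2$, while $\Ddim X_\tau\geq3$ for all closed points $\tau\neq0$.
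\end{corollary}

\begin{remark}
We do not know whether the converse of Theorem \ref{thm:fano} holds. It does hold after reduction modulo large primes (Appendix \ref{app:converse}).
\end{remark}

Let us describe the picture behind Theorem \ref{thm:nc}. The homology $H$ of $A$ is a finite-dimensional graded algebra. A Hochschild chain of length $s$ is a circle with $s+1$ marked points labelled by elements of $H$. If $q>0$ and $\Ddim A\leq q$, then, for a suitable choice of generator, every class in $HH_q(A)$ has a representative of length at most $q$. Semisimple algebras have no higher Hochschild homology, so one can arrange that each term either has labels of positive total degree or has a label in the radical of $H$. The $p$-fold cover of such a circle has labels of total degree at least $p$, or has $p$ labels in the radical. As the radical is nilpotent, it lies in a subcomplex whose connectivity grows linearly with $p$. Hochschild homology is bounded, so the Cartier map kills our class when $p$ is large. But the Cartier map is injective.

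In the commutative case one can evaluate the short cycle at the generic point, where it becomes a differential form. A composition series then takes the place of the Cartier map, and the proof of Theorem \ref{thm:fano} stays in characteristic zero.

Several of the ingredients are due to others. Proving vanishing theorems by letting Frobenius scale a quantity by $p$ is the method of Deligne, Illusie and Raynaud \cite{DI}. Noncommutative Cartier maps go back to Kaledin \cite{Ka}, and we use their injectivity in the form given by Mathew \cite{Ma}. Rezchikov \cite{Re} inserts a Hochschild cochain on the circle, whereas we insert an element of a filtration. The compatibility with filtrations that this requires is due to Antieau, Mathew, Morrow and Nikolaus \cite{AMMN}. The last step in the proof of Theorem \ref{thm:fano} is close in spirit to the theorem of Stafford and Van den Bergh \cite{SV} that noncommutative crepant resolutions force rational singularities.

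\vspace{5pt}
\paragraph{\bf Summary of paper.} Section \ref{sec:background} fixes conventions and relates the diagonal dimension to the length of Hochschild cycles. Section \ref{sec:radical} constructs the radical filtration and proves Theorem \ref{thm:nc}. Section \ref{sec:cone} proves Theorem \ref{thm:fano}. Section \ref{sec:examples} shows that Theorem \ref{thm:nc} is sharp and proves Corollary \ref{cor:family}.

\section{Background and Conventions}\label{sec:background}

\subsection{Dg algebras.}
Complexes are graded homologically, and tensor products are derived. A dg algebra over a ring is taken to be cofibrant as a complex. It is \emph{proper} if it is perfect as a complex, and \emph{smooth} if it is perfect as a bimodule. For a real number $c$, a complex or spectrum is \emph{$c$-connective} if its homotopy groups vanish in degrees less than $c$.

Suppose that $A\in\langle P\boxtimes Q\rangle_r$, with $P\in\Perf(A^{op})$ and $Q\in\Perf(A)$. Replace $A$ by the endomorphism algebra of any generator having $P^\vee$ and $Q$ as summands. This Morita equivalence preserves the diagonal bimodule and carries $P\boxtimes Q$ to a summand of the free bimodule. So whenever $\Ddim A\leq r$ we may assume that
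\begin{equation}\label{eq:level}
A\in\langle A\otimes A\rangle_r .
\end{equation}

\subsection{The length of a Hochschild cycle.}
For a bimodule $M$, the Hochschild complex
\[ HH(A,M)=\bigoplus_{s\geq0}M\otimes A^{\otimes s}[s] \]
has an increasing filtration by the \emph{length} $s$. Put $H=H_*(A)$ and $H_M=H_*(M)$, and assume that both are flat over the base. The filtration is exhaustive and starts at $s=0$, so it gives a convergent spectral sequence
\begin{equation}\label{eq:ss}
E^1_{s,t}=(H_M\otimes H^{\otimes s})_t,\qquad E^2_{s,t}=HH_s(H,H_M)_t\ \Longrightarrow\ HH_{s+t}(A,M).
\end{equation}
We call $t$ the \emph{internal degree}.

\begin{lemma}\label{lem:short}
If \eqref{eq:level} holds, then every class in $HH_*(A,M)$ is represented by a cycle of length at most $r$.
\end{lemma}

\begin{proof}
Let $B_j$ be the part of length at most $j$ of the two-sided bar resolution of $A$, with $B_{-1}=0$. Let $C_j$ be the cone of $B_{j-1}\to A$, so that $C_0=A$. The extra degeneracy is a null-homotopy of $C_j\to C_{j+1}$ as a map of complexes. This map therefore kills every bimodule morphism from a shift of $A\otimes A$. By induction on $r$, a composite of $r+1$ such maps kills every morphism from an object of $\langle A\otimes A\rangle_r$; this is the ghost lemma \cite{Ro}. Hence $A\to C_{r+1}$ is zero, and $B_r\to A$ has a section in the derived category of bimodules. Tensoring with $M$ over $A\otimes A^{op}$ proves the claim.
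\end{proof}

\subsection{The Cartier map.}
For an $\EE_1$-ring $A$ we write
\[ \phi\colon THH(A)\to THH(A)^{tC_p} \]
for the cyclotomic structure map \cite{NS}. For algebras over $\F_p$ it is a noncommutative form of the inverse Cartier isomorphism; see \cite[\S6]{Re}. We need two of its properties.

\begin{theorem}[Mathew]\label{thm:mathew}\leavevmode
\begin{enumerate}
\item For every $THH(\F_p)$-module $Y$ in spectra with $S^1$-action, there is a natural equivalence $Y^{tC_p}\simeq(Y\otimes_{THH(\F_p)}\F_p)^{tS^1}$.
\item Let $A$ be a smooth and proper dg algebra over $\F_p$ with a smooth and proper lift to $\Z/p^2$. Suppose that $HH_i(A/\F_p)=0$ for $|i|>p$. Then $\phi$ is injective on homotopy groups.
\end{enumerate}
\end{theorem}

Part (1) is \cite[Proposition 2.13]{Ma}. For (2), recall that $THH_*(\F_p)=\F_p[\sigma]$. The map $\phi$ identifies its target with $THH(A)[\sigma^{-1}]$ by \cite[Proposition 2.15]{Ma}, and $THH_*(A)$ has no $\sigma$-torsion by \cite[Theorem 1.2 and Proposition 3.4]{Ma}.

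\section{The radical filtration and the cyclotomic structure}\label{sec:radical}

In this section we prove Theorem \ref{thm:nc}. The spaces $HH_q(A)$ and $HH_{-q}(A)$ are dual \cite{Sh}, so we take $q>0$. We assume that $HH_q(A)\neq0$ and that \eqref{eq:level} holds with $r=q$, and we derive a contradiction.

\subsection{An integral model.}

\begin{lemma}\label{lem:model}
Under these assumptions there is a smooth and proper dg algebra over some ring $\Lambda=\Z[1/N]$, again denoted by $A$, with the following properties.
\begin{enumerate}
\item Condition \eqref{eq:level} holds with $r=q$.
\item The $\Lambda$-module $HH_*(A/\Lambda)$ is free of finite rank, and $HH_q(A/\Lambda)\neq0$.
\item The algebra $H=H_*(A)$ has a homogeneous ideal $J$ with $J^\ell=0$ for some $\ell\geq1$. Each $J^j/J^{j+1}$ is free of finite rank. The algebra $H/J$ is separable over $\Lambda$, and its unit is part of a homogeneous basis.
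\end{enumerate}
\end{lemma}

\begin{proof}
By To\"en's theorem \cite{To}, a smooth and proper dg algebra over a filtered colimit of commutative rings descends to a smooth and proper dg algebra over one of them. So $A$ is defined over a finitely generated $\Q$-subalgebra $R$ of the ground field. Condition \eqref{eq:level} involves finitely many perfect bimodules and morphisms, so it holds over $R$ after enlarging $R$. The complex $HH(A/R)$ is perfect. After inverting an element of $R$ its homology is free, and hence commutes with base change. Specializing at a closed point, we may assume that the ground field is a number field $\kappa$.

The field $\kappa$ is a direct factor of $\kappa\otimes_\Q\kappa$. It follows that $A$ is smooth and proper over $\Q$, that $A\otimes_\kappa A$ is a summand of $A\otimes_\Q A$, and that $HH(A/\Q)\simeq HH(A/\kappa)$. We may thus take $\kappa=\Q$.

Now repeat the descent for $\Q=\varinjlim\Z[1/N]$. This gives (1) and (2), and we may assume that $H$ is free. The Jacobson radical of $H\otimes\Q$ is homogeneous and nilpotent, and the quotient by it is separable. Let $J$ be its intersection with $H$. Then (3) holds after enlarging $N$.
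\end{proof}

We fix this model, and an integer $c$ such that $HH_i(A/\Lambda)=0$ for $|i|>c$. Note that $q\leq c$.

\subsection{The radical filtration.}
Choose a homogeneous basis of $H$ which contains $1$ and is adapted to the powers of $J$. For a basis element $a$, let $\ord(a)\in\{0,\dots,\ell-1\}$ be the largest $j$ with $a\in J^j$. Define its \emph{weight} to be
\[ w(a)=3\ell\,|a|+\ord(a), \]
and for $\lambda\in\Z$ let $\Fil^\lambda H$ be the span of the basis elements of weight at least $\lambda$.

Since $H$ is free and $A$ is cofibrant, homological perturbation gives a strictly unital minimal $A_\infty$-structure $(m_j)_{j\geq2}$ on $H$, quasi-isomorphic to $A$. Here $m_2$ is the product of $H$, and $m_j$ has degree $j-2$.

\begin{lemma}\label{lem:filtered}
Every $m_j$ respects the filtration $\Fil$.
\end{lemma}

\begin{proof}
For $j=2$ this holds because the $J$-adic filtration is multiplicative. For $j\geq3$ we have $3(j-2)\geq j$. So every basis element occurring in $m_j(a_1,\dots,a_j)$ has weight at least
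\[ 3\ell\sum_i|a_i|+3\ell(j-2)\ \geq\ 3\ell\sum_i|a_i|+j\ell\ \geq\ \sum_i w(a_i). \qedhere \]
\end{proof}

The unit has weight zero. Thus $(H,\Fil,m_\bullet)$ is a unital $A_\infty$-algebra in filtered complexes, and it refines $A$ to an $\EE_1$-algebra in the filtered derived $\infty$-category of $\Lambda$. For a commutative $\Lambda$-algebra $\Lambda'$, the base change $A_{\Lambda'}$ is then a filtered $\EE_1$-ring. Its cyclic bar constructions over the sphere and over $\Lambda'$ are filtered objects with $S^1$-action, related by
\begin{equation}\label{eq:basechange}
\Fil^\lambda THH(A_{\Lambda'})\otimes_{THH(\Lambda')}\Lambda'\simeq\Fil^\lambda HH(A_{\Lambda'}/\Lambda').
\end{equation}

\begin{lemma}\label{lem:conn}
Both $\Fil^\lambda THH(A_{\Lambda'})$ and $\Fil^\lambda HH(A_{\Lambda'}/\Lambda')$ are $\frac{\lambda-\ell}{3\ell}$-connective.
\end{lemma}

\begin{proof}
As a filtered object, $A_{\Lambda'}$ is the sum over the basis elements $a$ of a copy of $\Lambda'[|a|]$ of weight $w(a)$. In either case the object of $s$-simplices is therefore a sum indexed by the tuples $(a_0,\dots,a_s)$ with $\sum w(a_i)\geq\lambda$. The corresponding summand is $t$-connective, where $t=\sum|a_i|$, so it contributes to the realization in degrees at least $s+t$. Finally,
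\[ \lambda\leq3\ell t+(s+1)\ell\leq3\ell(s+t)+\ell. \qedhere \]
\end{proof}

The hypothesis on the diagonal dimension enters through the next lemma.

\begin{lemma}\label{lem:fil1}
The map $\pi_q\Fil^1HH(A/\Lambda)\to HH_q(A/\Lambda)$ is surjective.
\end{lemma}

\begin{proof}
Let $C$ be the cofiber of $\Fil^1HH(A/\Lambda)\to HH(A/\Lambda)$. It is filtered by length, and the associated spectral sequence has
\[ E^1_{s,t}=\big(H^{\otimes(s+1)}/\Fil^1H^{\otimes(s+1)}\big)_t . \]
A tensor of positive internal degree has positive weight, so $E^1_{s,t}=0$ for $t>0$. A tensor of basis elements of internal degree zero has positive weight exactly when one of its factors lies in $J$. Hence the row $t=0$ is the internal degree zero part of the Hochschild complex of $H/J$. The degree zero component of a separability idempotent of $H/J$ shows that $H/J$ is projective as a graded bimodule. Since $q>0$, we get $E^2_{q,0}=0$.

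Thus $E^\infty_{s,q-s}=0$ for all $s\leq q$, and every class of length at most $q$ in $\pi_qC$ vanishes. By Lemma \ref{lem:short}, the map $HH_q(A/\Lambda)\to\pi_qC$ is zero.
\end{proof}

\subsection{The Cartier formula for a filtration.}
The following statement plays the role which the formula for cap products plays in \cite{Re}. It has the same origin, namely that $\phi$ is levelwise a diagonal map.

\begin{proposition}[{cf.\ \cite[Appendix A]{AMMN}}]\label{prop:cartier}
For a $\Z$-filtered $\EE_1$-ring $B$ and any $\lambda\in\Z$, there is a commutative square
\[
\begin{tikzcd}
\Fil^\lambda THH(B)\ar[r]\ar[d] & THH(B)\ar[d,"\phi"]\\
(\Fil^{p\lambda}THH(B))^{tC_p}\ar[r] & THH(B)^{tC_p}.
\end{tikzcd}
\]
\end{proposition}

\begin{proof}
For a filtered spectrum $Y$, the Tate diagonal of $\Fil^\lambda Y$ gives maps
\[ \Fil^\lambda Y\to\big((\Fil^\lambda Y)^{\otimes p}\big)^{tC_p}\to\big(\Fil^{p\lambda}(Y^{\otimes p})\big)^{tC_p}. \]
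They form a lax symmetric monoidal natural transformation, compatible with the Tate diagonal of the underlying spectrum of $Y$. The map $\phi$ is constructed in \cite[\S\S III.2, III.3]{NS} by applying the Tate diagonal to each $B^{\otimes(s+1)}$. This maps the cyclic bar construction to the Tate construction of its $p$-fold edgewise subdivision, and one then passes to realizations. Applying the same construction to the transformation above gives the left vertical map and the square.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nc}]
Choose a prime $p\nmid N$ with $p>3\ell c+\ell$. Write $A_{(p)}$ and $A_p$ for the base changes of $A$ to $\Z_{(p)}$ and $\F_p$. By Lemma \ref{lem:model}(2), $HH_*(A_p/\F_p)$ is concentrated in degrees $[-c,c]$, and some $x\in HH_q(A/\Lambda)$ has nonzero image in it. By Lemma \ref{lem:fil1}, $x$ lifts to $\pi_q\Fil^1HH(A/\Lambda)$.

By B\"okstedt's computation, $THH_i(\Z)$ for $i>0$ is $\Z/j$ if $i=2j-1$ and is zero otherwise. So the fiber of $THH(\Z_{(p)})\to\Z_{(p)}$ is $(2p-1)$-connective. By Lemma \ref{lem:conn}, $\Fil^1THH(A_{(p)})$ is connective. Since $q\leq c<p$, it follows from \eqref{eq:basechange} that
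\[ \pi_q\Fil^1THH(A_{(p)})\to\pi_q\Fil^1HH(A_{(p)}/\Z_{(p)}) \]
is surjective. Lift $x$ along this map and reduce modulo $p$. We obtain a class in $\pi_q\Fil^1THH(A_p)$ whose image $y\in THH_q(A_p)$ is nonzero, because it remains nonzero in $HH_q(A_p/\F_p)$.

By Proposition \ref{prop:cartier}, $\phi(y)$ lies in the image of
\begin{equation}\label{eq:tate}
(\Fil^pTHH(A_p))^{tC_p}\to THH(A_p)^{tC_p}.
\end{equation}
By Theorem \ref{thm:mathew}(1) and \eqref{eq:basechange}, this map is obtained by applying $(-)^{tS^1}$ to
\[ \Fil^pHH(A_p/\F_p)\to HH(A_p/\F_p). \]
The source is concentrated in degrees greater than $c$, by Lemma \ref{lem:conn} and the choice of $p$. The target is concentrated in degrees at most $c$. The space of maps between them is therefore contractible, and so is the space of $S^1$-equivariant maps. Hence \eqref{eq:tate} is null and $\phi(y)=0$. This contradicts Theorem \ref{thm:mathew}(2).
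\end{proof}

\section{Differential forms on the anticanonical cone}\label{sec:cone}

In this section we prove Theorem \ref{thm:fano}. Let $k$ be the ground field and suppose that $\Ddim X=\dim X=n\geq1$. Choose a generator $E$ of $\Perf(X)$, having $\OO_X$ as a summand, such that $A=\RHom(E,E)$ satisfies \eqref{eq:level} with $r=n$. Put
\[ M=\RHom(E,E\otimes\omega_X^{-1}),\qquad H=H_*(A),\qquad H_M=H_*(M). \]

Let $K=k(X)$ and $\omega_K=\Omega^n_{K/k}$. Let $L$ be the fraction field of $\bigoplus_{m\geq0}\omega_K^{-m}$. A nonzero form $\nu\in\omega_K$ determines a dual element $t\in\omega_K^{-1}$, and $L=K(t)$. The tautological form
\[ \alpha=t\,\nu\in\Omega^n_{L/k} \]
is independent of $\nu$, and $d\alpha=dt\wedge\nu\neq0$.

\subsection{The tautological form as a trace.}
Let $V$ be the homology of $E$ at the generic point. It is a finite-dimensional graded $K$-vector space. The algebra $H$ acts on $V$, and $H_M$ maps to $\End_K(V)\otimes\omega_K^{-1}$. We regard the elements of both as operators on $V_L=V\otimes_KL$.

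\begin{lemma}\label{lem:trace}
There is a finite sum $z=\sum a_0\otimes a_1\otimes\dots\otimes a_n$ of tensors of homogeneous elements $a_0\in H_M$ and $a_1,\dots,a_n\in H$ with the following property. For every field extension $L'/L$ and every homogeneous basis of $V_{L'}$, we have
\begin{equation}\label{eq:trace}
\alpha=\frac1{n!}\sum\ \sum_{i_0,\dots,i_n}\pm\,a_0^{i_0i_1}\,da_1^{i_1i_2}\wedge\dots\wedge da_n^{i_ni_0}\quad\text{in }\Omega^n_{L'/k}.
\end{equation}
Here the first sum is over the terms of $z$, and superscripts denote matrix entries.
\end{lemma}

\begin{proof}
By Morita invariance and the Hochschild-Kostant-Rosenberg theorem,
\[ HH_n(A,M)=\bigoplus_jH^j(X,\Omega_X^{n+j}\otimes\omega_X^{-1})=H^0(X,\omega_X\otimes\omega_X^{-1}). \]
By Lemma \ref{lem:short}, the section $1$ is represented by a cycle of length at most $n$. Its component of length $n$ determines a class in $E^2_{n,0}=HH_n(H,H_M)_0$ in \eqref{eq:ss}. Let $z$ be a cycle representing this class.

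Restriction to the generic point gives a map to the spectral sequence of a dg algebra with homology $\End_K(V)$ and a bimodule with homology $\End_K(V)\otimes\omega_K^{-1}$. The summand $\OO_X$ of $E$ exhibits $K$ as a corner of this algebra. By graded Morita invariance, the inclusion of the corner is an isomorphism on $E^2$. So this spectral sequence is concentrated in internal degree zero, where it is $\Omega^s_{K/k}\otimes\omega_K^{-1}$. It follows that $z$ maps to the restriction of the section $1$, which is $\nu\otimes t$. Its image in
\[ HH_n(\End_{L'}(V_{L'})/k)\cong HH_n(L'/k)\cong\Omega^n_{L'/k} \]
is then $\alpha$. The first of these isomorphisms does not depend on a basis, and in any homogeneous basis it is given by the generalized trace \cite[\S1.2]{Lo}, with Koszul signs. The second sends $f_0\otimes\dots\otimes f_n$ to $\frac1{n!}f_0\,df_1\wedge\dots\wedge df_n$. This is \eqref{eq:trace}.
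\end{proof}

\subsection{The trace ring.}
Consider the operators on $V_L$ given by bases of $H$ and $H_M$, together with the projections onto the graded pieces of $V_L$. There are finitely many of these. Let $R\subset L$ be the $k$-algebra generated by the ordinary traces of all monomials in them, and let $\Pi\subset\End_L(V_L)$ be the $R$-algebra that they generate. By Procesi's theorem \cite{Pr}, which applies to any finite set of matrices over a commutative $k$-algebra, $R$ is finitely generated and $\Pi$ is a finite $R$-module.

Let $\mathcal H$ be the sum of the homology sheaves of $E$, modulo torsion. A monomial with $m$ factors from $H_M$ is induced by a map of sheaves $\mathcal H\to\mathcal H\otimes\omega_X^{-m}$. Since $\mathcal H$ is locally free in codimension one, its trace is a regular section. Thus $R$ is a graded subring of the anticanonical ring:
\[ R=\bigoplus_{m\geq0}R_m,\qquad R_m\subset H^0(X,\omega_X^{-m}). \]

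\begin{lemma}\label{lem:big}
The ring $R$ has transcendence degree $n+1$ over $k$. In particular, $-K_X$ is big.
\end{lemma}

\begin{proof}
Let $\bar L$ be an algebraic closure of $L$, and let $L_0\subset\bar L$ be the algebraic closure of the fraction field of $R$. The algebra $\Pi\otimes_RL_0$ is finite-dimensional over the algebraically closed field $L_0$. So every simple module over $\Pi\otimes_R\bar L$ is defined over $L_0$.

Choose a composition series of the $\Pi\otimes_R\bar L$-module $V_{\bar L}$. As $\Pi$ contains the projections, there is a homogeneous basis in which $\Pi$ acts by block triangular matrices whose diagonal blocks have entries in $L_0$. The indices in \eqref{eq:trace} form a closed path, so a nonzero term involves the entries of a single diagonal block. Hence $\alpha$ comes from $\Omega^n_{L_0/k}$, and $d\alpha$ comes from $\Omega^{n+1}_{L_0/k}$. In characteristic zero $d\alpha$ remains nonzero over $\bar L$, so $\Omega^{n+1}_{L_0/k}\neq0$.
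\end{proof}

\begin{lemma}\label{lem:integral}
If a discrete valuation ring $\OO_v$ of $L$ contains $R$, then $d\alpha$ lies in the image of $\Omega^{n+1}_{\OO_v/k}$.
\end{lemma}

\begin{proof}
Let $W\subset V_L$ be an $\OO_v$-lattice. Since $\Pi$ is finite over $R$, the module $\Pi W$ is again a lattice. It is stable under $\Pi$, and in particular it has a homogeneous basis. In this basis all the matrix entries in \eqref{eq:trace} lie in $\OO_v$. Now apply $d$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:fano}.}
Choose $m\geq2$ such that $\bigoplus_jR_{jm}$ is generated by $R_m$. Then $R$ is integral over $k[R_m]$. Let $\mu\colon Y\to X$ be a log resolution of the linear system $|R_m|$, and write
\[ \mu^*|R_m|=\mathfrak f+\sum_ib_iZ_i,\qquad K_Y=\mu^*K_X+\sum_i(e_i-1)Z_i. \]
Here $\mathfrak f$ is a base point free linear system, and $\sum Z_i$ has simple normal crossings. We claim that
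\begin{equation}\label{eq:klt}
me_i>b_i\quad\text{for all }i.
\end{equation}

Fix $i$ and drop it from the notation. Take $\nu$ to be a generator of $\omega_X$ near the generic point of $\mu(Z)$, and let $t$ be its dual. Define a discrete valuation on $L=K(t)$ by
\[ v\Big(\sum_jf_jt^j\Big)=\min_j\big(m\ord_Z(f_j)-bj\big),\qquad f_j\in K. \]
An element of $R_m$ has the form $ft^m$ with $\ord_Z(f)\geq b$. So $\OO_v$ contains $R_m$, and therefore contains $R$.

Choose \'etale coordinates $x_1,\dots,x_n$ on $Y$ near a general point of $Z$, with $Z=\{x_1=0\}$. Together with $t$ they form a transcendence basis of $L$. None of the derivations $t\partial_t$, $x_1\partial_{x_1}$, $\partial_{x_2},\dots,\partial_{x_n}$ decreases $v$. Put
\[ \xi=m\,x_1\partial_{x_1}-b\,t\partial_t. \]
Then
\[ v\big(\xi(g)-v(g)\,g\big)>v(g)\qquad\text{for all }g\in L^\times. \]
Indeed, this is immediate for $g=ft^j$ with $f\in K$, and it passes to polynomials in $t$ and then to their quotients. So $\xi$ maps $\OO_v$ into its maximal ideal $\mathfrak m_v$.

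Evaluate a form $g_0\,dg_1\wedge\dots\wedge dg_{n+1}$, with all $g_j\in\OO_v$, on $(t\partial_t,\xi,\partial_{x_2},\dots,\partial_{x_n})$. The result is $g_0$ times a determinant with entries in $\OO_v$ and one row in $\mathfrak m_v$. By Lemma \ref{lem:integral}, the value of $d\alpha$ on these derivations lies in $\mathfrak m_v$. On the other hand,
\[ \nu=u\,x_1^{e-1}dx_1\wedge\dots\wedge dx_n\qquad\text{with }\ord_Z(u)=0, \]
so this value is $m\,u\,t\,x_1^{e}$. Its valuation is $me-b$, which proves \eqref{eq:klt}.

Let $D$ be $\frac1m$ times a general member of $|R_m|$. Then
\[ \mu^*(K_X+D)=K_Y+\tfrac1mG+\sum_i\big(\tfrac{b_i}m-e_i+1\big)Z_i \]
for a general $G\in\mathfrak f$. By Bertini's theorem, $G+\sum Z_i$ has simple normal crossings. All the coefficients are less than $1$, so $(X,D)$ is klt. Moreover $D\sim_\Q-K_X$ is big, by Lemma \ref{lem:big}. Write $D\sim_\Q D'+D''$ with $D'$ ample and $D''$ effective. For small rational $\epsilon>0$, put $D_\epsilon=(1-\epsilon)D+\epsilon D''$. The pair $(X,D_\epsilon)$ is klt, and $-(K_X+D_\epsilon)\sim_\Q\epsilon D'$ is ample. \qed

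\section{Examples and families}\label{sec:examples}

Throughout this section, $k$ is algebraically closed of characteristic zero.

\subsection{Fermat double covers.}

\begin{proposition}\label{prop:sharp}
For $n\geq1$, let $X$ be the double cover of $\PP^n$ defined by
\[ y^2+x_0^{2n+2}+\dots+x_n^{2n+2}=0. \]
Then $X$ is smooth, $\omega_X$ is trivial, and $\Ddim X=n+1$.
\end{proposition}

\begin{proof}
The branch divisor is smooth of degree $2n+2$. This gives the first two claims, and Corollary \ref{cor:cy} gives the lower bound.

Let $\Gamma$ be the group of diagonal linear transformations preserving the equation up to a scalar. Its identity component is $\mathbb G_m$, acting with weights $(n+1,1,\dots,1)$. The quotient of the punctured affine hypersurface by $\Gamma$ is thus the stack $\mathcal X=[X/G]$, where $G=\pi_0(\Gamma)$.

Since the weights add up to the degree, Orlov's theorem \cite{Or} identifies $\Perf(\mathcal X)$ with the $\Gamma$-equivariant singularity category of the affine hypersurface. By Futaki and Ueda \cite{FU}, the latter is $\Perf(B^{\otimes(n+1)})$, where $B$ is the path algebra of a quiver of type $A_{2n+1}$. See \cite{HIMO} for both statements in this equivariant form.

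The algebra $B$ has a projective bimodule resolution of length one, so $B^{\otimes(n+1)}$ has one of length $n+1$. Hence the diagonal of $\mathcal X$ lies in $\langle P\boxtimes Q\rangle_{n+1}$ for some $P,Q\in\Perf(\mathcal X)$. Its pullback to $X\times X$ is the sum of the structure sheaves of the graphs of the elements of $G$, and this sum has $\OO_\Delta$ as a summand.
\end{proof}

\subsection{Proof of Corollary \ref{cor:family}.}
Put $T_0=\Spec k$ and $\mathcal Y_0=\PP^2$. Inductively, put $T_{j+1}=\mathcal Y_j$, and let $\mathcal Y_{j+1}$ be the blow-up of $\mathcal Y_j\times_{T_j}\mathcal Y_j$ along its diagonal. Then $\mathcal Y_9\to T_9$ is a smooth projective family over a smooth irreducible base. It parametrizes all sequences of nine successive point blow-ups of $\PP^2$.

Blowing up torus-fixed points gives a toric fiber. A smooth projective toric variety has a resolution of its diagonal by sums of line bundles, of length equal to its dimension \cite{HHL}. So this fiber has diagonal dimension $2$.

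On a dense open set $U\subset T_9$, the nine points are distinct and lie on a smooth cubic. The strict transform of the cubic is an irreducible anticanonical curve of self-intersection zero. So the anticanonical class is nef and is not big. By Theorem \ref{thm:fano}, the fibers over $U$ have diagonal dimension at least $3$.

Choose an irreducible curve in $T_9$ which passes through the toric point and meets $U$. Let $0$ be a point of its normalization lying over the toric point. We take $T$ to be an affine neighborhood of $0$ such that $T\setminus\{0\}$ maps to $U$. \qed

\appendix
\section{A converse in positive characteristic}\label{app:converse}

A smooth projective variety $X$ over an algebraically closed field of characteristic $p$ is \emph{globally $F$-regular} if, for every effective divisor $D$, the map $\OO_X\to F^e_*\OO_X(D)$ splits for some $e$. By Schwede and Smith \cite{SS}, the reductions of a variety of Fano type are globally $F$-regular over a dense open subset of the base of any arithmetic model. The following observation is therefore a partial converse to Theorem \ref{thm:fano}.

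\begin{proposition}
If $X$ is globally $F$-regular of dimension $n$, then $\Ddim X=n$.
\end{proposition}

\begin{proof}
Only the upper bound needs proof. Choose a finite, generically \'etale map $g\colon X\to\PP^n$. It is flat. Put $Z=X\times_{\PP^n}X$ and $\omega_g=\omega_X\otimes g^*\omega_{\PP^n}^{-1}$. Pulling back Beilinson's resolution of the diagonal of $\PP^n$ shows that $\mathcal K=\OO_Z\otimes\mathrm{pr}_2^*\omega_g$ lies in $\langle P\boxtimes Q\rangle_n$ for some $P$ and $Q$.

The sheaf $\mathcal K$ is the relative dualizing sheaf of $\mathrm{pr}_1\colon Z\to X$, and $\Delta$ is a section of this projection. Duality and restriction therefore give maps
\[ \Delta_*\OO_X\to\mathcal K\to\Delta_*\omega_g. \]
Their composite is an isomorphism where $g$ is \'etale, so it is given by a nonzero section of $\omega_g$.

Let $\Phi\colon X\to X'$ be an iterate of the relative Frobenius for which the resulting map $\OO_{X'}\to\Phi_*\omega_g$ splits. Then $\Delta_*\OO_{X'}$ is a summand of $(\Phi\times\Phi)_*\mathcal K$, which lies in $\langle\Phi_*P\boxtimes\Phi_*Q\rangle_n$. So $\Ddim X'\leq n$. As $X'$ is the base change of $X$ along an automorphism of the ground field, the same bound holds for $X$.
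\end{proof}

\end{document}
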